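# The Szemerédi–Trotter theorem and improved sum-product estimates in function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $m$ points and $n$ lines in the plane over $\mathbb F_q((t))$ have $O(q^{1/3}m^{2/3}n^{2/3}+m+n)$ incidences. This is sharp, including the power of $q$. We also raise the sum-product exponent in $\mathbb F_q((t))$ from $6/5$ to $4/3+10/4407$ for odd $q$, and to $223/172>1.296$ for even $q$. The main new tool is a non-archimedean form of polynomial partitioning.

## 1. Introduction

Throughout, $F=\mathbb F_q((t))$, which contains $\mathbb F_q(t)$. We write $X\ll Y$ if $X\le CY$ for an absolute constant $C$, independent of $q$. We write $X\lesssim Y$ if $X\ll Y(\log 2|A|)^{O(1)}$, where $A$ is the set under discussion. The number of representations of $x$ as $b+c$ with $b\in B$, $c\in C$ is $r_{B+C}(x)$, and similarly for the other operations. The multiplicative energy $E^\times(A)$ counts the solutions of $ab=cd$ in $A$.

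### Previous results

Jones's thesis [J, Theorem 6.1], in joint work with Bloom [BJ], proves that every finite $A\subset\mathbb F_q(t)$ satisfies
$$|A+A|^3|AA|^2\gg_q|A|^{6-o(1)},\qquad\text{hence}\qquad \max(|A+A|,|AA|)\gg_q|A|^{6/5-o(1)}.\tag{1}$$
Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] record this, in the form $q^{-1/5}|A|^{6/5-o(1)}$, as the best known lower bound in $F$. They also show that the true exponent in $F$ is less than $2$.

Jones asked [J, §6.6] whether function fields admit an incidence bound almost as strong as the Szemerédi–Trotter theorem. Bays and Martin [BM] obtained a power saving over the trivial bound. Tartarotti [T] proved
$$I(P,L)\ll_q|P|^{8/9}|L|^{5/9}+|P|+|L|,$$
where $I(P,L)$ is the number of incidences between the points $P$ and the lines $L$.

The prime-field incidence bound in [J] has been superseded by the sharp theorem of Lewko [Le]; see also Miao and Xie [MX]. Lewko's theorem holds in every field of characteristic $p$, and gives the sum-product exponent $49/38-o(1)$ when $|A|\le p^{1/3}$. It contains a term $|P||L|/p$, so it gives no power saving when $p$ is fixed and the sets are large.

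### New results

**Theorem 1.** *Let $A\subset F$ be finite and nonempty. Put $n=|A|$, $K=|A+A|/n$ and $M=|AA|/n$.*

*(a) If $q$ is odd, then $E^\times(A)\ll q|A+A|^2\log 2n$. Hence $K^2M\gtrsim n/q$.*

*(b) If $q$ is odd, then $K^{874}M^{595}\gtrsim(n/q)^{493}$.*

*(c) If $q$ is even, then $K^{85}M^{87}\gtrsim(n/q)^{51}$.*

*Consequently*
$$\max(|A+A|,|AA|)\gtrsim q^{-\delta}|A|^{1+\delta},\qquad 
\delta=\begin{cases}\frac{493}{1469}=\frac13+\frac{10}{4407}&q\text{ odd},\\[3pt] \frac{51}{172}=0.2965\ldots&q\text{ even}.\end{cases}$$

In this notation (1) reads $K^3M^2\gg_q n^{1-o(1)}$. Thus (a) and (c) strengthen the whole inequality, for every $q$. We do not reach the exponent $4/3$ in characteristic two.

**Theorem 2.** *For any finite sets $P$ of points and $L$ of lines in $F^2$,*
$$I(P,L)\ll q^{1/3}|P|^{2/3}|L|^{2/3}+|P|+|L|.$$

This answers Jones's question, and it is sharp already over $\mathbb F_q[t]$. To see this, let $U_a$ be the set of polynomials of degree less than $a$. Take $P=U_a\times U_{a+b-1}$ and the lines $y=cx+c'$ with $c\in U_b$, $c'\in U_{a+b-1}$. For all $a,b\ge1$,
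$$I(P,L)=q^{2a+2b-1}=q^{1/3}|P|^{2/3}|L|^{2/3}.$$

### Methods and credit

There are two new geometric ingredients.

The first (§2) replaces the polynomial partitioning of Guth and Katz [GK], which gives a proof of the real Szemerédi–Trotter theorem [KMS]. We choose an extremal lattice of polynomials, in the spirit of Langton's semistable reduction [La]. The cells are the fibres of the resulting reduction map.

The second (§4) replaces the ordering of slopes in Solymosi's argument [So] by a decomposition into annuli.

With these in hand, §§5–6 follow the strategy developed over $\mathbb R$ by Konyagin and Shkredov [KS], Shakan [Sh], Rudnev and Stevens [RS], Bloom [B] and Cushman [C]. The exponent $4/3+10/4407$ is the one Cushman obtained for real sets. We give complete proofs of Theorems 1 and 2.

## 2. Non-archimedean polynomial partitioning

Let $v$ be the $t$-adic valuation, let $\mathcal O=\mathbb F_q[[t]]$, and let a bar denote reduction modulo $t$. A *direction* is a one-dimensional subspace of $\mathbb F_q^D$, and $[w]$ is the direction spanned by $w\neq0$. Every nonzero $u\in F^D$ can be written uniquely as $t^hu'$ with $u'\in\mathcal O^D$ and $\overline{u'}\ne0$. Define $\operatorname{red}(u)=[\overline{u'}]$.

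**Lemma 3.** *Let $P\subset F^2$ have $m\ge1$ points. Let $V$ be the space of polynomials in $F[x,y]$ of degree at most $d$, and let $D=\dim V=\binom{d+2}2$. There are a basis $f_1,\dots,f_D$ of $V$ and a set $Z\subset P$ with the following properties.*

*(i) Some nonzero element of $V$ vanishes on $Z$.*

*(ii) Put $\rho(p)=\operatorname{red}(f_1(p),\dots,f_D(p))$. For every subspace $W\subset\mathbb F_q^D$,*
$$\#\{p\in P\setminus Z:\rho(p)\subset W\}\le\frac{2m}D\dim W.$$

The map $\rho$ is defined on all of $F^2$, because $V$ contains the constants.

*Proof.* A *lattice* is the $\mathcal O$-span of a basis of $V$. Fix a lattice $\Lambda_0$, with basis $g_1,\dots,g_D$, whose elements take values in $\mathcal O$ on $P$. For a lattice $\Lambda\subset\Lambda_0$ and $p\in P$, define the nonnegative integers
$$\iota(\Lambda)=\dim_{\mathbb F_q}\Lambda_0/\Lambda,\qquad h_\Lambda(p)=\min_{f\in\Lambda}v(f(p)).$$
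Let $H$ be a large integer and put
$$\Phi(\Lambda)=\sum_{p\in P}\min(h_\Lambda(p),H)-\frac{2m}D\,\iota(\Lambda).$$
We have $\Phi(\Lambda_0)\ge0$, and $\Phi(\Lambda)\ge0$ forces $\iota(\Lambda)\le DH/2$. So $\Phi$ takes only finitely many nonnegative values, and some $\Lambda$ maximises it. Let $f_1,\dots,f_D$ be a basis of this $\Lambda$, and let $Z=\{p\in P:h_\Lambda(p)\ge H\}$.

Suppose (i) fails. Then there are $p_1,\dots,p_D\in Z$ with $\det(g_i(p_j))\ne0$. The matrix expressing the $f_i$ in terms of the $g_i$ has determinant of valuation $\iota(\Lambda)$. Therefore
$$DH\le v\big(\det(f_i(p_j))\big)=\iota(\Lambda)+v\big(\det(g_i(p_j))\big)\le \frac{DH}2+v\big(\det(g_i(p_j))\big).$$
The last term is bounded independently of $H$, since $P$ has finitely many $D$-tuples. This is a contradiction when $H$ is large enough.

For (ii), consider the lattice
$$\Lambda'=\Big\{\sum_i c_if_i:\ c\in\mathcal O^D,\ \bar c\cdot w=0\text{ for all }w\in W\Big\}.$$
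It satisfies $\iota(\Lambda')=\iota(\Lambda)+\dim W$. We have $h_{\Lambda'}(p)\ge h_\Lambda(p)$ for every $p$, with strict inequality when $\rho(p)\subset W$. Thus each point counted in (ii) increases the sum in $\Phi$ by at least $1$. Now (ii) follows from $\Phi(\Lambda')\le\Phi(\Lambda)$. ∎

The next lemma shows that a line meets few fibres of $\rho$.

**Lemma 4.** *Let $\varphi\in F[x]^D$ be nonzero, with coordinates of degree at most $d$. Let $X\subset F$ be a finite set on which $\varphi$ has no zero. The directions $\operatorname{red}\varphi(x)$, for $x\in X$, number at most $qd+1$ and span a space of dimension at most $d+1$.*

*Proof.* The values of $\varphi$ lie in the $F$-span $U$ of its $d+1$ coefficient vectors. The module $U\cap\mathcal O^D$ is free of rank at most $d+1$, and its reduction contains all the directions. This proves the second assertion.

For the first, rescale the variable so that $X\subset\mathcal O$. Multiply $\varphi$ by a power of $t$ so that it has coefficients in $\mathcal O$ and $\bar\varphi\ne0$. Let $e(\varphi)\le d$ be the degree of $\bar\varphi$, and let $\operatorname{lc}(\varphi)$ be the direction of the leading coefficient vector of $\bar\varphi$. It suffices to prove the following.

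*Claim. At most $q\,e(\varphi)$ directions other than $\operatorname{lc}(\varphi)$ occur.*

If $e(\varphi)=0$, only $\operatorname{lc}(\varphi)$ occurs. In general we induct on an integer $j\ge0$ such that the elements of $X$ are distinct modulo $t^j$. If $j=0$ then $|X|\le1$, and the claim follows.

Let $j\ge1$. Factor
$$\bar\varphi(x)=\psi(x)\prod_{a\in\mathbb F_q}(x-a)^{e_a},$$
where $\psi\in\mathbb F_q[x]^D$ and $\psi(a)\ne0$ for every $a\in\mathbb F_q$. For $a\in\mathbb F_q$ write
$$\varphi_a(x)=\varphi(a+tx)=\sum_i t^ic_ix^i,\qquad c_i\in\mathcal O^D.$$
Here $\bar c_{e_a}$ is a nonzero multiple of $\psi(a)$. So the coefficient of $x^{e_a}$ has valuation exactly $e_a$, and all later coefficients have larger valuation. Hence $e(\varphi_a)\le e_a$, and if equality holds then $\operatorname{lc}(\varphi_a)=[\psi(a)]$.

Apply the induction hypothesis to $\varphi_a$ and $\{x\in\mathcal O:a+tx\in X\}$. It shows that $X\cap(a+t\mathcal O)$ contributes at most $qe_a$ directions other than $[\psi(a)]$. This is immediate if $e(\varphi_a)=e_a$. Otherwise this set contributes at most $q(e_a-1)+1$ directions in all.

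If $\psi$ is constant, every $[\psi(a)]$ equals $\operatorname{lc}(\varphi)$, and the total is at most $q\sum_a e_a=q\,e(\varphi)$. If $\psi$ is not constant, then $\sum_a e_a\le e(\varphi)-1$. The total, including the directions $[\psi(a)]$, is then at most $q\sum_a e_a+q\le q\,e(\varphi)$. ∎

## 3. Proof of Theorem 2

**Proposition 5.** *Let $P\subset F^2$ have $m$ points, and let $2\le s\le2\sqrt m$. The number of lines containing at least $s$ points of $P$ is $O(qm^2/s^3)$.*

*Proof.* If $s<8q$, counting pairs of points gives the bound $O(m^2/s^2)$, which suffices. Otherwise apply Lemma 3 with $d=\lfloor s/(8q)\rfloor\ge1$. Call the nonempty fibres of $\rho$ on $P\setminus Z$ *cells*.

The polynomial in Lemma 3(i) vanishes identically on at most $d\le s\le16m^2/s^3$ lines. Discard these. Let $\ell$ be any other line with at least $s$ points of $P$. Then $|\ell\cap Z|\le d$.

Apply Lemma 4 to the restriction of $(f_1,\dots,f_D)$ to $\ell$. It shows that $\ell$ meets at most $qd+1$ cells, and that their directions lie in a subspace of dimension at most $d+1$. Summing over the cells $C$ that meet $\ell$, we get
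$$\sum_C\big(|\ell\cap C|-1\big)\ge s-d-(qd+1)\ge \frac s2,$$
and, by Lemma 3(ii),
$$\sum_C|C|\le\frac{2m(d+1)}D=\frac{4m}{d+2}\le\frac{32qm}s.$$
By Cauchy–Schwarz,
$$\sum_C\frac{|\ell\cap C|\,(|\ell\cap C|-1)}{|C|}\ge\frac{(s/2)^2}{32qm/s}=\frac{s^3}{128qm}.\tag{2}$$
Two distinct points lie on exactly one line. So the left side of (2), summed over all lines, is at most $\sum_{\text{all cells}}(|C|-1)\le m$. Hence there are at most $128qm^2/s^3$ such lines $\ell$. ∎

To deduce Theorem 2, let $m=|P|$ and assume $P$ and $L$ are nonempty. By inclusion–exclusion, any $j$ lines have at most $m+\binom j2$ incidences with $P$. Taking $j=\lceil\sqrt m\rceil$ shows that fewer than $\sqrt m$ lines contain more than $2\sqrt m$ points. These lines therefore contribute at most $2m$ incidences.

For any $s_0\ge2$, summing Proposition 5 dyadically shows that the other lines contribute $O(s_0|L|+qm^2/s_0^2)$. Take $s_0=\max\big(2,(qm^2/|L|)^{1/3}\big)$. ∎

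## 4. Annuli and the proof of Theorem 1(a)

A *ball* is a set $\{x\in F:v(x-c)\ge\alpha\}$ with $\alpha\in\mathbb Z$. It is the disjoint union of $q$ balls of the next size, its *children*. An *annulus* with centre $c$ is a set
$$\{x\in F:\alpha\le v(x-c)\le\beta\},\qquad\alpha\in\mathbb Z,\quad\beta\in\mathbb Z\cup\{\infty\}.$$
Every ball is an annulus, and so is a ball with one smaller ball removed.

**Lemma 6.** *Let $S\subset F$ be finite, with $|S|\ge N\ge2$. There are at least $|S|/(3qN)$ disjoint annuli, each containing at least $N$ points of $S$.*

*Proof.* Fix a ball containing $S$. Call a ball inside it *heavy* if it contains at least $N$ points of $S$. The heavy balls form a finite rooted tree. Assign each point of $S$ to the smallest heavy ball containing it. Each heavy ball receives fewer than $qN$ points, since these points lie in its non-heavy children.

Suppose the tree has $l$ leaves. It has fewer than $l$ branching vertices, and the vertices with exactly one heavy child form at most $2l$ descending paths. Cut each path greedily into consecutive segments, each receiving between $N$ and $(q+1)N$ points, and a remainder receiving fewer than $N$. If there are $g$ segments in all, then
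$$|S|\le2lqN+2lN+g(q+1)N\le3qN(l+g).$$
Each leaf is an annulus. Each segment also gives an annulus, namely its top ball minus the heavy child of its bottom ball. These $l+g$ annuli are disjoint, and each contains at least $N$ points of $S$. ∎

For finite $B\subset F^\times$, put $B_\lambda=\{b\in B:\lambda b\in B\}$. Then $E^\times(B)=\sum_\lambda|B_\lambda|^2$.

**Lemma 7.** *Let $q$ be odd and let $N\ge2$ be an integer. Suppose that $|S|\ge4N$ and $|B_\lambda|\ge\tau\ge1$ for all $\lambda\in S$. Then there are an $N$-element set $S_0\subset S$ and sets*
$$V_\lambda\subset\{(b,\lambda b):b\in B_\lambda\},\qquad|V_\lambda|\ge\tau/4\qquad(\lambda\in S_0),$$
*such that*
$$\Big|\bigcup_{\lambda\ne\lambda'\in S_0}(V_\lambda+V_{\lambda'})\Big|\le\frac{12qN|B+B|^2}{|S|}.$$

*Proof.* Since $q$ is odd, we can choose a subset of $\mathbb F_q^\times$ containing exactly one element of each pair $\{a,-a\}$. Give $x\in F$ the sign $+$ if $x=0$ or its first nonzero coefficient lies in this subset, and the sign $-$ otherwise. Leading terms of the same sign cannot cancel, so
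$$v(x+x')=\min(v(x),v(x'))\quad\text{whenever $x$ and $x'$ have the same sign}.\tag{3}$$

Let $\Omega$ be an annulus with parameters $c,\alpha,\beta$. A vector $(x,y)$ with $x\ne0$ has slope $y/x\in\Omega$ exactly when
$$\alpha+v(x)\le v(y-cx)\le\beta+v(x).$$
Colour such a vector by the signs of $x$ and $y-cx$, using four colours. By (3), the sum of two such vectors of the same colour has nonzero first coordinate and has slope in $\Omega$.

Lemma 6 gives at least $|S|/(12qN)$ disjoint annuli, each containing at least $4N$ elements of $S$. For each $\lambda\in S$ in such an annulus, let $V_\lambda$ be a largest colour class of $\{(b,\lambda b):b\in B_\lambda\}$. In each annulus, select $N$ slopes whose sets $V_\lambda$ have the same colour.

The corresponding unions of sumsets lie in $(B+B)\times(B+B)$. Unions from different annuli are disjoint, because their slopes lie in disjoint sets. Take the smallest union. ∎

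For distinct slopes we have $|V_\lambda+V_{\lambda'}|=|V_\lambda||V_{\lambda'}|\ge\tau^2/16$. So, for odd $q$, the case $N=2$ gives
$$\tau^2\,\#\{\lambda:|B_\lambda|\ge\tau\}\ll q|B+B|^2.\tag{4}$$
If there are fewer than eight such $\lambda$, then (4) holds trivially, because $|B_\lambda|\le|B+B|$.

Sum (4) over dyadic $\tau$ with $B=A\setminus\{0\}$. The element $0$ adds only $O(n^2)$ to the energy, so $E^\times(A)\ll q|A+A|^2\log2n$. Finally, $E^\times(A)\ge n^4/|AA|$ by Cauchy–Schwarz. This proves Theorem 1(a). ∎

## 5. Third moments

For a finite nonempty subset $B$ of an abelian group, define
$$\mathfrak c(B)=\sup_C\frac{\|1_B*1_C\|_3}{|C|^{2/3}},\qquad\kappa(B)=\frac{\mathfrak c(B)^3}{|B|^2}.$$
The supremum is over finite nonempty sets $C$, and norms use counting measure. The quantity $\kappa$ is called *control* in [B]. We have $\kappa\le1$, and $\mathfrak c$ is monotone and subadditive under unions. For subsets of $F$, these symbols refer to addition, and $\kappa_\times$ refers to the group $F^\times$.

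Part (a) of the next lemma is the argument of Schoen and Shkredov [SS]. Part (b) is Cushman's refinement [C] of [RS]; for real sets it appears in this form in [ZWZ, Lemma 5.1]. We give the proofs because we need them in groups with torsion.

**Lemma 8.** *Let $A$ be a set of $n\geq1$ elements in an abelian group, and let $\kappa=\kappa(A)$. Then*

*(a) $|A-A|\gg\kappa^{-3/5}n$;*

*(b) $|A+A|\gtrsim\kappa^{-17/29}n$.*

*Proof.* Let $B\subset A$ and let $C$ be finite. The function $f=1_B*1_C$ has $\|f\|_1\le n|C|$. By the definition of $\kappa$ and Hölder's inequality,
$$\|f\|_3\le\kappa^{1/3}(n|C|)^{2/3},\qquad\|f\|_2\le\kappa^{1/4}(n|C|)^{3/4},\qquad\|f\|_{3/2}\le\kappa^{1/6}(n|C|)^{5/6}.\tag{5}$$
Define $\theta_\pm(a,a',b)=(a\pm b,a'\pm b)$. For either sign, the number of ordered pairs of triples in $B^3$ with the same image is $\sum_x r_{B-B}(x)^3\le\kappa n^4$. By Cauchy–Schwarz,
$$|\mathcal T|^2\le\kappa n^4\,|\theta_\pm(\mathcal T)|\qquad\text{for every }\mathcal T\subset B^3.\tag{6}$$

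(a) Put $D=A-A$ and $K=|D|/n$. Let $\mathcal T$ consist of the triples $(a,a',b)\in A^3$ with $r_{A-A}(a-a')\ge n/(2K)$. Then $|\mathcal T|\ge n^3/2$, and by (5),
$$|\theta_-(\mathcal T)|\le\frac{2K}n\sum_{x,x'\in D}r_{A-A}(x-x')=\frac{2K}n\|1_A*1_D\|_2^2\le2\kappa^{1/2}K^{5/2}n^2.$$
Now (6) gives $\kappa^{3/2}K^{5/2}\gg1$.

(b) Put $K=|A+A|/n$ and $\eta=1/(6\log_2 2n)$. For nonempty $B\subset A$, call $x$ *popular* if $r_{B+B}(x)\ge\eta|B|^2/(4Kn)$. At most $\eta|B|^2/4$ pairs in $B^2$ have an unpopular sum. Let $B^\flat$ be the set of $a\in B$ such that $a+b$ is popular for at least $3|B|/4$ elements $b\in B$. Then $|B^\flat|\ge(1-\eta)|B|$.

Let $\mathcal E(B)=\sum_x r_{B-B}(x)^{12/7}$, which lies between $1$ and $n^3$. Iterate $B\mapsto B^\flat$, starting from $A$. The value of $\mathcal E$ can halve at most $3\log_2n$ times. So we reach a set $B$ with
$$|B|\ge n/2,\qquad\mathcal E(B^\flat)\ge\mathcal E(B)/2.$$
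Write $\mathcal E=\mathcal E(B)$ and $r=r_{B-B}$. By dyadic pigeonholing, there are a set $Y$ and a number $\Delta\geq 1$ such that $r_{B^\flat-B^\flat}\ge\Delta$ on $Y$ and $|Y|\Delta^{12/7}\gtrsim\mathcal E$.

Let $\mathcal T$ consist of the triples $(a,a',b)\in B^\flat\times B^\flat\times B$ for which $a-a'\in Y$ and both $a+b$ and $a'+b$ are popular. Then $|\mathcal T|\gg\Delta|Y|n$. Popularity and Hölder's inequality give
$$|\theta_+(\mathcal T)|\lesssim\frac{K^2}{n^2}\,\#\{(b_i)\in B^4:b_1+b_2-b_3-b_4\in Y\}\le\frac{K^2}{n^2}\,\|1_B*r\|_3\,\|1_B*1_Y\|_{3/2}.$$
Split $r$ into dyadic level sets and apply (5) to each. Together with Hölder's inequality, this gives
$$\|1_B*r\|_3\lesssim\kappa^{1/3}n^{2/3}\|r\|_{3/2},\qquad\|r\|_{3/2}\le\|r\|_1^{1/5}\|r\|_{12/7}^{4/5}\le n^{2/5}\mathcal E^{7/15}.$$
Insert these bounds and the last bound of (5) into (6). The result is
$$\mathcal E^{7/6}\lesssim\Delta^2|Y|^{7/6}\lesssim\kappa^{3/2}K^2n^{19/10}\mathcal E^{7/15},$$
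so $\mathcal E^{7/10}\lesssim\kappa^{3/2}K^2n^{19/10}$. Finally,
$$\frac{n^3}K\ll\sum_x r(x)^2\le\mathcal E^{7/9}\Big(\sum_x r(x)^3\Big)^{2/9}\lesssim\kappa^{17/9}K^{20/9}n^3.$$
Thus $\kappa^{17}K^{29}\gtrsim1$. ∎

The next two lemmas are where the incidence theorem is used.

**Lemma 9.** *Let $B,Q,R\subset F^\times$ be finite and nonempty. If $r_{QR}(b)\ge T>0$ for all $b\in B$, then*
$$\mathfrak c(B)^3\ll\frac{q|Q|^2|R|^2}{T^3}\log2|B|.$$

*Proof.* Fix a finite set $C$ and a number $s$ with $1\le s\le\min(|B|,|C|)$. Put $X=\{x:r_{B+C}(x)\ge s\}$ and $J=|Q||R||C|$. By dyadic summation over $s$, it suffices to show that
$$|X|\ll qJ^2/(sT)^3.\tag{7}$$
Note that $T\le\min(|Q|,|R|)$ and $T|B|\le|Q||R|$.

Apply Theorem 2 to the points $Q\times X$ and the lines $y=wx+c$ with $w\in R$, $c\in C$. This gives
$$sT|X|\ll q^{1/3}(J|X|)^{2/3}+|Q||X|+|R||C|.$$
We may assume $X\neq\emptyset$. There are three cases.

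- If the first term is largest, (7) follows directly.
- If the second is largest, then $sT\ll|Q|$, so $(sT)^2\ll J$. Also $|X|\le|B||C|/s\le J/(sT)$. These give (7).
- If the third is largest, then $|X|\ll|R||C|/(sT)$. Also $(sT)^2\le(|B|T)(|C||Q|)\le|Q|J$. These give (7). ∎

**Lemma 10.** *Let $X,Y\subset F$ each have at most $k\ge1$ elements. The equation*
$$\frac{x_1+y_1}{x_2+y_2}=\frac{x_3+y_3}{x_4+y_4},\qquad x_i\in X,\quad y_i\in Y,\quad x_i+y_i\ne0,$$
*has $O(qk^6\log2k)$ solutions.*

*Proof.* We use the standard reduction to collinear triples (compare [MRS]). By Cauchy–Schwarz, the count is at most $|Y|^2$ times the number of solutions with $(y_1,y_2)=(y_3,y_4)$.

In such a solution the points $(-y_1,-y_2)$, $(x_1,x_2)$ and $(x_3,x_4)$ are collinear, and the first differs from the other two. They lie in the grid $G=(X\cup-Y)\times(X\cup-Y)$, which has at most $|G|^{1/2}\le2k$ points on any line. By Proposition 5, the number of these triples is at most
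$$\sum_{\ell:\,|\ell\cap G|\ge2}|\ell\cap G|^3\ll qk^4\log2k.\qquad∎$$

## 6. Proof of Theorem 1(b) and (c)

We may assume $n\geq 2$ and $0\notin A$, since removing $0$ affects only the constants. Both parts use the following observation.

**Lemma 11.** *Suppose that every $B\subset A$ with $|B|\ge n/2$ has a nonempty subset $B'$ with*
$$\frac{\mathfrak c(B')^3}{|B'|^3}\lesssim\frac\Gamma n.\tag{8}$$
*Then some $A'\subset A$ with $|A'|\ge n/2$ has $\kappa(A')\lesssim\Gamma$.*

*Proof.* Remove such sets $B'$ from $A$ one at a time, until their union $A'$ has at least $n/2$ elements. By subadditivity, $\mathfrak c(A')\lesssim(\Gamma/n)^{1/3}|A'|$. ∎

### Proof of (c)

We verify (8) with $\Gamma=(q/n)M^{29/17}$. Let $B\subset A$ with $|B|\ge n/2$.

Lemma 8(b), applied in $F^\times$, gives $\kappa_\times(B)\gtrsim M^{-29/17}$. By the definition of $\kappa_\times$ and dyadic pigeonholing, there are nonempty finite sets $C,X\subset F^\times$ and a number $s\ge1$ such that
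$$r_{BC}\ge s\text{ on }X,\qquad s^3|X|\gtrsim M^{-29/17}n^2|C|^2.$$
Then $\sum_{b\in B}r_{X/C}(b)\ge s|X|$. List the summands in decreasing order as $w_1\ge w_2\ge\cdots$. Since $\sum_{j\le n}1/j\ll\log2n$, some $j$ has $jw_j\gtrsim s|X|$.

Let $B'$ consist of the corresponding first $j$ elements of $B$. Lemma 9, with $Q=X$, $R=C^{-1}$ and $T=w_j$, gives
$$\frac{\mathfrak c(B')^3}{|B'|^3}\lesssim\frac{q|X|^2|C|^2}{(s|X|)^3}\lesssim\frac{qM^{29/17}}{n^2}.$$
This is (8).

Take $A'$ from Lemma 11. In characteristic two, $A'-A'\subset A+A$. So Lemma 8(a) gives
$$K^{-5/3}\ll\kappa(A')\lesssim(q/n)M^{29/17}.$$
Raising this to the power $51$ proves (c). ∎

### Proof of (b)

We verify (8) with
$$\Gamma=(q/n)^{29/2}K^{24}M^{35/2}.$$
Let $B\subset A$ with $|B|\ge n/2$, and put $E=E^\times(B)\gg n^3/M$. Choose $\tau\ge1$ so that the set $S=\{\lambda:\tau\le|B_\lambda|<2\tau\}$ satisfies $|S|\tau^2\gtrsim E$. For a large absolute constant $C_0$, put
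$$N=\left\lceil\frac{C_0\,qK^2n^2}{|S|\tau^2}\right\rceil.$$
By (4), the fraction is at least $2$ when $C_0$ is large. Hence
$$2\le N\ll\frac{qK^2n^2}{|S|\tau^2}\lesssim\frac{qK^2M}n.\tag{9}$$

Suppose first that $|S|<8N$. Then (9) gives $|S|\tau\ll q^{1/2}Kn$, so
$$n^3/M\lesssim|S|\tau^2\ll q^{1/2}Kn^2.$$
Thus $KM\gtrsim n/q$, and so $\Gamma\gtrsim1$. In this case (8) holds with $B'=B$, because $\kappa(B)\le1$. From now on assume $|S|\ge8N$.

**Step 1: many of the sets $B_\lambda$ have additive structure.** We claim that, for at least half of the $\lambda\in S$, there are sets $X,Y\subset F$ of size at most $2\tau$ with
$$\sum_{u\in B_\lambda}r_{X+Y}(u)\gg\tau^2/N^2.\tag{10}$$
Call such $\lambda$ *good*. It suffices to find a good element in an arbitrary $S'\subset S$ with $|S'|\ge|S|/2$.

Apply Lemma 7 to $S'$. It gives $\binom N2$ sets $V_\lambda+V_{\lambda'}$, each of size at least $\tau^2/16$, whose union has size at most
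$$\frac{24qNK^2n^2}{|S|}\le\frac{24N^2\tau^2}{C_0}\le\frac12\binom N2\frac{\tau^2}{16}.$$
By inclusion–exclusion, there are distinct pairs $\{\lambda_1,\lambda_2\}\ne\{\lambda_3,\lambda_4\}$ with
$$|(V_{\lambda_1}+V_{\lambda_2})\cap(V_{\lambda_3}+V_{\lambda_4})|\gg\tau^2/N^2.$$
Relabel so that $\lambda_4\notin\{\lambda_1,\lambda_2,\lambda_3\}$. Each point of the intersection gives elements $b_i\in B_{\lambda_i}$ with
$$b_1+b_2=b_3+b_4,\qquad\lambda_1b_1+\lambda_2b_2=\lambda_3b_3+\lambda_4b_4,$$
and the point is determined by $(b_1,b_2)$. Eliminating $b_4$ gives
$$b_1=\frac{\lambda_4-\lambda_2}{\lambda_1-\lambda_4}\,b_2+\frac{\lambda_3-\lambda_4}{\lambda_1-\lambda_4}\,b_3.$$
Both coefficients are nonzero. So $\lambda_1$ is good, with $X$ and $Y$ dilates of $B_{\lambda_2}$ and $B_{\lambda_3}$.

**Step 2: good slopes are popular ratios of $AA$.** Let $\lambda$ be good, and let $w$ be the restriction of $r_{X+Y}$ to $B_\lambda$. Define
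$$g(z)=\sum_{b\in B,\ u\in B_\lambda,\ bu=z}w(u).$$
This function is supported on $B\cdot B_\lambda$, and $\sum_z g(z)\gg n\tau^2/N^2$ by (10). By Cauchy–Schwarz and Lemma 10,
$$\sum_z g(z)^2=\sum_x r_{B/B}(x)\sum_{u/u'=x}w(u)w(u')\lesssim E^{1/2}(q\tau^6)^{1/2}.$$
Another application of Cauchy–Schwarz gives $|B\cdot B_\lambda|\ge T$ for every good $\lambda$, where
$$T\gtrsim\frac{n^2\tau}{q^{1/2}N^4E^{1/2}}.$$
If $z\in B\cdot B_\lambda$, then both $z$ and $\lambda z$ lie in $AA$. Hence $r_{AA/AA}(\lambda)\ge T$.

**Step 3: choosing $B'$.** By averaging, some $a\in B$ lies in $B_\lambda$ for at least $|S|\tau/(2n)$ good $\lambda$. Let
$$B'=\{\lambda a:\lambda\text{ good},\ a\in B_\lambda\}\subset B.$$
Then
$$T|B'|\gtrsim\frac{n|S|\tau^2}{q^{1/2}N^4E^{1/2}}\gtrsim\frac{nE^{1/2}}{q^{1/2}N^4}\gg\frac{n^{5/2}}{q^{1/2}M^{1/2}N^4}.$$
Apply Lemma 9 with $Q=a\cdot AA$ and $R=(AA)^{-1}$, and then use (9):
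$$\frac{\mathfrak c(B')^3}{|B'|^3}\lesssim\frac{q(Mn)^4}{(T|B'|)^3}\lesssim\frac1n\Big(\frac qn\Big)^{5/2}M^{11/2}N^{12}\lesssim\frac\Gamma n.$$
This proves (8).

Lemma 11 and Lemma 8(b) now give
$$K^{-29/17}\lesssim\kappa(A')\lesssim(q/n)^{29/2}K^{24}M^{35/2}.$$
Raising this to the power $34$ proves (b). ∎

## 7. Other fields

**Corollary 12.** *Theorems 1 and 2 hold in every field of positive characteristic that has a valuation with residue field $\mathbb F_q$.*

*Proof.* If the valuation is trivial, the field is $\mathbb F_q\subset F$. Otherwise pass to the henselisation, which has the same residue field. Anscombe and Fehm [AF] proved that equicharacteristic henselian nontrivially valued fields with the same residue field satisfy the same existential sentences. The existence of a counterexample with prescribed cardinalities is an existential sentence. So any counterexample would give one in $F$. ∎

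With a suitable $q$, this covers every finitely generated field of positive characteristic, since each has a valuation with finite residue field (see [BM, T]).
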